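\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Hn}{\mathscr{H}^{n-1}}
\newcommand{\Ln}{\mathscr{L}^{n}}
\newcommand{\SO}{\mathrm{SO}(n)}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Geometric rigidity with cracks]{Geometric rigidity with cracks, linearized fracture\\ and the limits of complex-ellipticity}
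\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the rigidity estimate of Friesecke, James and M\"uller to deformations with cracks, in every dimension. Outside a set whose perimeter is controlled by the area of the crack, a $GSBV^p$-map is $W^{1,p}$-close to a single rigid motion, with an error that is linear in the elastic strain. As a consequence, we derive the linearized Griffith energy from nonlinear brittle fracture in every dimension, with no second-gradient or curvature regularization. We also show that, in the presence of cracks, complex-ellipticity no longer guarantees rigidity: for a certain complex-elliptic operator $\A(D)$ on $\R^4$, every measurable map is a limit in measure of $SBV$-maps $u$ whose measure $\A u$ is carried by a jump set of arbitrarily small area.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A rigidity estimate says that a map which almost solves an overdetermined system is close to an exact solution. For a linear first-order operator $\A(D)$, the relevant condition is \emph{complex-ellipticity}. It characterizes Korn's inequality on domains~\cite{Smith70} and the existence of traces in $BV^\A$~\cite{BDG20}. Arroyo-Rabasa~\cite{AR26} has recently shown that it also forces the lowest-dimensional part of the measure $\A u$ to be a jump across a hypersurface, exactly as for gradients. The basic nonlinear example is the theorem of Friesecke, James and M\"uller~\cite{FJM02}: for every Sobolev map $y$ on a Lipschitz domain there is a rotation $R$ with
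\begin{equation}\label{eq:FJM}
 \|\nabla y-R\|_{L^p(\Omega)}\le C\,\|\dist(\nabla y,\SO)\|_{L^p(\Omega)},\qquad 1<p<\infty .
\end{equation}

Fracture mechanics, one of the motivations of~\cite{AR26}, requires more. There $y$ jumps across an unknown crack $J_y$, and Griffith's energy controls only the area $\Hn(J_y)$. Neither the shape of the crack nor the size of the jump is controlled. The question is which rigidity estimates survive, once a set of size comparable to the crack is discarded.

For the symmetric gradient, the answer is known. Chambolle, Conti and Francfort~\cite{CCF16} proved a Korn--Poincar\'e inequality by slicing. The corresponding Korn inequality was obtained in the plane in~\cite{CFI17} and, building on~\cite{CCI19}, in all dimensions by Cagnetti, Chambolle and Scardia~\cite{CCS22}. For $\SO$, Chambolle, Giacomini and Ponsiglione~\cite{CGP07} settled the case of zero strain. A quantitative estimate was obtained in the plane by Friedrich and Schmidt~\cite{FS15}, and Friedrich~\cite{Fri17} used it to linearize planar Griffith energies. To our knowledge, the results available for $n\ge3$ require an additional term in the energy, which penalizes either $\nabla^2y$~\cite{Fri20} or the curvature of the free surfaces~\cite{FKZ}.

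We remove these restrictions. In every dimension, and for every $1<p<\infty$, we prove that
\[
 \|\nabla y-R\|_{L^p(\Omega\smallsetminus\omega)}\le C\,\|\dist(\nabla y,\SO)\|_{L^p(\Omega)},
 \qquad \Per(\omega)\le C\,\Hn(J_y),
\]
where the set $\omega$ depends only on the crack (see Theorem~\ref{thm:main} and Corollary~\ref{cor:rigidity}). We then show that nonlinear Griffith energies $\Gamma$-converge, in the small-strain limit, to the linearized Griffith energy (see Theorem~\ref{thm:gamma}). This is the counterpart, for brittle materials, of the theorem of Dal Maso, Negri and Percivale~\cite{DNP02}.

Both proofs rest on the Cayley transform. If $\nabla y$ is a rotation, then the displacement $y-x$, regarded as a function of the \emph{midpoint} $\frac12(x+y)$, has a skew-symmetric gradient. This change of variables, which is classical for monotone maps~\cite{AA99,Minty62}, turns the nonlinear problem into the linear one with no quadratic error. The midpoint map need not be invertible, and we replace its inverse by a push-forward counted with signs.

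It is natural to expect that every complex-elliptic operator remains rigid in the presence of small cracks. This is false, and rigidity can be lost completely (see Theorem~\ref{thm:flex}). Thus a theory of brittle fracture in $BV^\A$ needs more structure than the theory of fine properties in~\cite{AR26}.

\section{Set-up}

Throughout, $n\ge2$. We write $B_r(x)$ for open balls, $B_r=B_r(0)$ and $Q_r=(-r,r)^n$. A \emph{rigid motion} is a map $a(x)=Rx+b$ with $R\in\SO$. We denote by $\partial^*P$ the reduced boundary of $P$, by $e(u)$ the symmetric approximate gradient of $u$, and by $\adj F$ the adjugate matrix, so that $F\adj F=(\det F)I$. Finally, $Mf$ is the centered maximal function of the extension of $f$ by zero. We refer to~\cite{AFP00} for the theory of $SBV$.

\begin{definition}[Deformations with cracks]
Let $U\subset\R^n$ be bounded and open, and let $1\le p<\infty$. A measurable map $y:U\to\R^n$ belongs to $GSBV^p(U)$ if all truncations $(-t)\vee y_i\wedge t$ belong to $SBV(U)$, the approximate gradient $\nabla y$ belongs to $L^p(U)$, and the jump set satisfies $\Hn(J_y)<\infty$. The \emph{strain} of $y$ is
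\[
 f_y:=\dist(\nabla y,\SO).
\]
\end{definition}

We use the following known results.
\begin{enumerate}
\item[(R1)] Estimate~\eqref{eq:FJM} holds for $y\in W^{1,p}(\Omega,\R^n)$ on every bounded connected Lipschitz domain; see~\cite[Thm.~3.1]{FJM02} and, for $p\ne2$, \cite[Sect.~2.4]{CS06}.
\item[(R2)] If $u\in SBV(Q_4,\R^n)$, there are a skew-symmetric matrix $A$, a vector $b$ and a set $S\subset Q_2$ such that $|S|\le C\Hn(J_u)$ and $\int_{Q_2\smallsetminus S}|u(z)-Az-b|\,dz\le C\int_{Q_4}|e(u)|$; see~\cite{CCF16}.
\item[(R3)] If $y\in SBV(U,\R^n)$, $\Hn(J_y)<\infty$ and $\nabla y\in\SO$ a.e., then $y$ is a rigid motion on each set of a Caccioppoli partition of $U$; see~\cite[Thm.~1.1]{CGP07}.
\item[(R4)] If $z_k\in SBV(U)$ and $\|z_k\|_\infty+\|\nabla z_k\|_2+\Hn(J_{z_k})$ is bounded, then a subsequence converges in $L^1$ to some $z\in SBV(U)$. Moreover $\nabla z_k\rightharpoonup\nabla z$ in $L^2$, and $\Hn(J_z\cap V)\le\liminf_k\Hn(J_{z_k}\cap V)$ for every open $V\subset U$; see~\cite[Thms.~4.7--4.8]{AFP00}.
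\end{enumerate}

Our main result is the following.

\begin{theorem}[Rigidity with cracks]\label{thm:main}
Let $\Omega\subset\R^n$ be a bounded connected Lipschitz domain and let $1<p<\infty$. There is a constant $C=C(\Omega,p)$ with the following property. For every Borel set $J\subset\Omega$ with $\Hn(J)<\infty$ there is an at most countable union of balls $\omega=\bigcup_iB_{r_i}(x_i)$, with
\begin{equation}\label{eq:content}
 \sum_i r_i^{n-1}\le C\,\Hn(J),
\end{equation}
such that, for every $y\in GSBV^p(\Omega)$ with $J_y\subset J$, there are a map $v\in W^{1,p}(\Omega,\R^n)$ and a rigid motion $a$ satisfying
\[
 v=y\ \text{ a.e. in }\Omega\smallsetminus\omega,\qquad
 \|v-a\|_{W^{1,p}(\Omega)}\le C\,\|\dist(\nabla y,\SO)\|_{L^p(\Omega)} .
\]
\end{theorem}

No injectivity, orientation or boundedness of $y$ is assumed, and the strain may be arbitrarily small compared with the area of the crack. Observe that~\eqref{eq:content} implies
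\begin{equation}\label{eq:pervol}
 \Per(\omega)\le C\,\Hn(J),\qquad |\omega|\le C\,\Hn(J)^{\frac n{n-1}} .
\end{equation}

\begin{definition}[Complex-ellipticity]
Let $K$ be a linear subspace of $\R^{n\times n}$ and let $\pi$ be the orthogonal projection onto $K^\perp$. The operator $\A(D)u=\pi(Du)$ is \emph{$\C$-elliptic} if its symbol $b\mapsto\pi(b\otimes\xi)$ is injective on $\C^n$ for all $\xi\in\C^n\smallsetminus\{0\}$. Equivalently, $\C\otimes K$ contains no matrix of rank one.
\end{definition}

The symmetric gradient corresponds to the tangent space of $\SO$ at the identity. Our second result shows that its complex-ellipticity does not account for (R2) or for Theorem~\ref{thm:main}.

\begin{theorem}[Flexibility]\label{thm:flex}
There is a subspace $K\subset\R^{4\times4}$ whose operator $\A(D)$ is $\C$-elliptic and which has the following property. For every measurable $v:(0,1)^4\to\R^4$ and every $\delta>0$, there is $u\in SBV((0,1)^4,\R^4)$ such that
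\[
 \nabla u\in K\ \text{ a.e.},\qquad \mathscr H^3(J_u)\le\delta,\qquad |\{|u-v|>\delta\}|\le\delta .
\]
\end{theorem}

The kernel of a $\C$-elliptic operator is finite-dimensional~\cite{Smith70}, hence closed under convergence in measure. Taking $v$ outside this kernel, we see that no analogue of (R2) holds for this operator, whichever $L^p$-norm of $\pi(\nabla u)$ is placed on the right-hand side.

\section{Applications}

\subsection{Rigidity and Sobolev inequalities}
Theorem~\ref{thm:main}, \eqref{eq:pervol} and the Sobolev embedding for $v-a$ give at once:

\begin{corollary}\label{cor:rigidity}
Let $\Omega$ and $p$ be as in Theorem~\ref{thm:main}, and let $q\in[1,\infty]$ be such that $W^{1,p}(\Omega)\subset L^q(\Omega)$. For every $y\in GSBV^p(\Omega)$ there are a rigid motion $Rx+b$ and a set $\omega$, satisfying~\eqref{eq:pervol} with $J=J_y$, such that
\[
 \|y-Rx-b\|_{L^q(\Omega\smallsetminus\omega)}+\|\nabla y-R\|_{L^p(\Omega\smallsetminus\omega)}\le C(\Omega,p,q)\,\|f_y\|_{L^p(\Omega)} .
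\]
\end{corollary}

\subsection{Linearization of Griffith energies}
Let $W:\R^{n\times n}\to[0,\infty]$ be a Borel function, of class $C^2$ near $I$, such that
\[
 W(RF)=W(F)\ \text{ for }R\in\SO,\qquad W(I)=0,\qquad W\ge c\,\dist^2(\cdot,\SO),
\]
for some $c>0$. The quadratic form $\mathcal Q=D^2W(I)$ depends only on the symmetric part of its argument, and is positive definite on symmetric matrices.

The limit space was introduced by Dal Maso~\cite{DM13}. A measurable map $u:\Omega\to\R^n$ belongs to $GBD(\Omega)$ if there is a finite measure that bounds $|D_\xi(\psi(u\cdot\xi))|$ for all $\xi\in S^{n-1}$ and all $\psi\in C^1(\R,[0,1])$ with $0\le\psi'\le1$. The slices $u^\xi_z(t)=u(z+t\xi)\cdot\xi$ are then in $BV_{loc}$ for a.e.\ $z\in\xi^\perp$. We have $u\in GSBD^2(\Omega)$ if, in addition, these slices are in $SBV_{loc}$, $e(u)\in L^2$ and $\Hn(J_u)<\infty$. Set
\[
 \mathcal E_\eps(y)=\frac1{\eps^2}\int_\Omega W(\nabla y)+\Hn(J_y),\qquad
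 \mathcal E_0(u)=\frac12\int_\Omega\mathcal Q(e(u))+\Hn(J_u)
\]
for $y\in GSBV^2(\Omega)$ and $u\in GSBD^2(\Omega)$, and extend both functionals by $+\infty$ to all measurable maps.

\begin{theorem}[Linearization]\label{thm:gamma}
Let $\Omega\subset\R^n$ be a bounded Lipschitz domain.
\begin{enumerate}
\item[(i)] Let $\eps_k\to0$ and $\sup_k\mathcal E_{\eps_k}(y_k)<\infty$. Along a subsequence, there are a Caccioppoli partition $(P_j)$ of $\Omega$, rigid motions $a_k^j$ and a map $u\in GSBD^2(\Omega)$ such that the displacements
\[
 u_k^j:=\eps_k^{-1}\big((a_k^j)^{-1}\circ y_k-\id\big)
\]
converge in measure to $u$ on $P_j$, while $|u_k^j|\to\infty$ in measure on $\Omega\smallsetminus P_j$. Moreover,
\[
 \liminf_{k\to\infty}\mathcal E_{\eps_k}(y_k)\ge\frac12\int_\Omega\mathcal Q(e(u))+\Hn\Big(J_u\cup\bigcup_j(\Omega\cap\partial^*P_j)\Big).
\]
\item[(ii)] As $\eps\to0$, the functionals $u\mapsto\mathcal E_\eps(\id+\eps u)$ $\Gamma$-converge to $\mathcal E_0$ with respect to convergence in measure.
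\end{enumerate}
\end{theorem}

The sets $P_j$ are the fragments of the broken body, and each is linearized around its own rigid motion.

\section{Auxiliary lemmas}

The goal of this section is Lemma~\ref{lem:base}, a rigidity estimate on a single ball that holds outside a set of small volume. Constants depend only on $n$, unless otherwise stated.

We start with two elementary facts. Let $\Hn(J)<\infty$ and $\eta>0$. By Vitali's $5r$-covering lemma, there is a union of open balls $\omega(J,\eta)$, whose radii satisfy $\sum_ir_i^{n-1}\le5^{n-1}\eta^{-1}\Hn(J)$, such that
\begin{equation}\label{eq:cover}
 \Hn(J\cap B_r(x))\le\eta\,r^{n-1}\qquad\text{whenever }B_r(x)\not\subset\omega(J,\eta).
\end{equation}
Next, let $y\in GSBV^1(B)$, where $B$ is a ball of radius $r$, and let $c_i$ be a median of $y_i$ in $B$. The functions $1\wedge t^{-1}(y_i-c_i)_\pm$ vanish on half of $B$, so Poincar\'e's inequality in $BV$ gives
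\begin{equation}\label{eq:median}
 |\{x\in B:|y-c|>t\}|\le Cr\Big(\frac1t\int_B|\nabla y|+\Hn(J_y\cap B)\Big),\qquad t>0 .
\end{equation}

The first lemma is a variant of Ambrosio's Lipschitz truncation~\cite{Amb94}. It separates the exceptional set due to the crack, which has small perimeter, from the one due to the strain.

\begin{lemma}[Lipschitz truncation]\label{lem:lip}
Let $y\in GSBV^1(B_3)$, $f=f_y$ and $\delta=\Hn(J_y)$. There are a $C$-Lipschitz map $\bar y:\R^n\to\R^n$ and sets $\omega,Z$ with
\[
 \Per(\omega)\le C\delta,\qquad|\omega|\le C\delta^{\frac n{n-1}},\qquad|Z|\le C\int_{\{f>1\}}f,
\]
such that $y=\bar y$ and $\nabla y=\nabla\bar y$ a.e.\ in $B_1\smallsetminus(\omega\cup Z)$.
\end{lemma}

\begin{proof}
Take $\omega=\omega(J_y,\eta)$, with $\eta=\eta(n)$ small, and $Z=\{Mf>2\}$. The bound on $|Z|$ is the weak-type maximal inequality. Let $G$ be the set of points of $B_1\smallsetminus(\omega\cup Z)$ at which $y$ is approximately continuous. For $x\in G$ and $r\le2$, the average of $|\nabla y|$ over $B_r(x)$ is at most $C$. By~\eqref{eq:cover} and~\eqref{eq:median}, there is $c_{x,r}\in\R^n$ with
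\[
 |B_r(x)\cap\{|y-c_{x,r}|>Cr\}|\le2^{-n-2}|B_r| .
\]
Two such exceptional sets cannot cover a ball of radius $r/2$. Hence $|c_{x,r}-c_{x,r/2}|\le Cr$, and $|c_{x,r}-c_{x',r}|\le Cr$ if $x'\in G$ and $r=|x-x'|$. Since $c_{x,r}\to y(x)$ as $r\to0$, we obtain $|y(x)-y(x')|\le C|x-x'|$ on $G$. Let $\bar y$ be a Lipschitz extension of $y|_G$.
\end{proof}

The second lemma provides a substitute for $w\circ m^{-1}$ when $m$ is not injective.

\begin{lemma}[Signed push-forward]\label{lem:push}
Let $m,w:\R^n\to\R^n$ be Lipschitz, with $\det\nabla m\ne0$ a.e., and let $P$ be a bounded set of finite perimeter. Then
\begin{equation}\label{eq:push}
 u(z):=\sum_{x\in P\cap m^{-1}(z)}w(x)\,\operatorname{sgn}\det\nabla m(x)
\end{equation}
is defined for a.e.\ $z$ and belongs to $SBV(\R^n,\R^n)$. Moreover, $J_u\subset m(\partial^*P)$ up to an $\Hn$-null set, and
\[
 \int_{\R^n}|e(u)|\le\int_P|\sym(\nabla w\,\adj\nabla m)| .
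\]
\end{lemma}

\begin{proof}
Let $G=\adj\nabla m$. By the area formula, $u\in L^1$ and, for $\zeta\in C_c^1(\R^n)$,
\[
 \int u\,\partial_l\zeta=\int_Pw\,(\partial_l\zeta)(m)\det\nabla m=\int_Pw\;\nabla(\zeta\circ m)\cdot Ge_l .
\]
The field $Ge_l$ is bounded and, by Piola's identity, divergence-free. Replace it by its mollifications and apply the Gauss--Green formula on $P$. The inner normal components of the mollifications have a weak-$*$ cluster point $\beta_l\in L^\infty(\Hn\lfloor_{\partial^*P})$. In the limit,
\[
 Du=m_\#\big(\nabla w\,G\,\Ln\lfloor_P\big)+m_\#\big(w\otimes\beta\,\Hn\lfloor_{\partial^*P}\big),
\]
where $m_\#$ is the push-forward of measures. The first term is absolutely continuous, because $\det\nabla m\ne0$ a.e. The second is carried by $m(\partial^*P)$. This set has finite $\Hn$-measure, so it carries no Cantor part. All the assertions follow.
\end{proof}

\begin{lemma}[Rigidity in measure]\label{lem:base}
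Let $\Lambda=15\sqrt n$. For every $\theta\in(0,1)$ there are $\eta,C_\theta>0$ with the following property. If $y\in GSBV^1(B_{\Lambda r})$ and $\Hn(J_y)\le\eta r^{n-1}$, then there is a rigid motion $a$ such that
\[
 \Big|\Big\{x\in B_r:|y(x)-a(x)|>C_\theta\,r^{1-n}\int_{B_{\Lambda r}}f_y\Big\}\Big|\le\theta|B_r| .
\]
\end{lemma}

\begin{proof}
By scaling, $r=1$. It suffices to prove the estimate with $\int f_y$ replaced by an arbitrary number $\eps>\int f_y$. Indeed, as $\eps\downarrow\int f_y$ the resulting rigid motions remain bounded, and Fatou's lemma applies along a convergent subsequence.

Let $\eta\le1$ be small. If $\eps\ge\eta$, then $\int_{B_1}|\nabla y|\le C\eps/\eta$, and the claim follows from~\eqref{eq:median} with $a(x)=x+c$. We may therefore assume that $\eps<\eta$.

\medskip
\emph{Step 1: The midpoint map.}
Let $B=B_{5\sqrt n}$. A rescaling of Lemma~\ref{lem:lip} gives a $C$-Lipschitz map $\bar y$, equal to $y$ a.e.\ in $B\smallsetminus(\omega\cup Z)$, with
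\begin{equation}\label{eq:small}
 |\omega|+\Per(\omega)\le C\eta,\qquad|Z|\le C\eps,\qquad\int_{B\smallsetminus\omega}f_{\bar y}\le C\eps .
\end{equation}
In particular $\int_Bf_{\bar y}^2\le C\eta$. By (R1), after composing $y$ and $\bar y$ with a rigid motion, we have $\|\bar y-\id\|_{W^{1,2}(B)}^2\le C\eta$.

For a.e.\ $x$, the polynomial $t\mapsto\det(I+t\nabla\bar y(x))$ has at most $n$ zeros. By Fubini's theorem we can fix $t\in(1,1+\eps)$ for which it is nonzero for a.e.\ $x$. Set
\[
 m=\tfrac12(\id+t\bar y),\qquad w=t\bar y-\id .
\]
These maps are $C$-Lipschitz, and $\|m-\id\|^2_{W^{1,2}(B)}\le C\eta$. Hence
\[
 \|m-\id\|_{L^\infty(B)}+\int_B|\det\nabla m-1|\le\kappa,
\]
where $\kappa=\kappa(\eta)\to0$ as $\eta\to0$. We assume that $\kappa<1$.

\medskip
\emph{Step 2: Almost injectivity.}
Let $N(z)=\#(B\cap m^{-1}(z))$. By Brouwer's theorem, $N\ge1$ on $B_{5\sqrt n-\kappa}$. By the area formula, $\int N\le|B|+\kappa$. Thus $|\{N\ge2\}|\le\int(N-1)_+\le C\kappa$. For every Borel set $S$, the area formula also gives
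\begin{equation}\label{eq:preimage}
 |B\cap m^{-1}(S)|\le\kappa+\int_SN\le|S|+C\kappa .
\end{equation}
Finally, $|B\cap\{\det\nabla m\le0\}|\le\kappa$.

\medskip
\emph{Step 3: The Cayley transform.}
Define $u$ by~\eqref{eq:push}, with $P=B\smallsetminus\omega$. Since $m(\partial B)$ does not meet $Q_4$, Lemma~\ref{lem:push} and~\eqref{eq:small} give $\Hn(J_u\cap Q_4)\le C\eta$. Consider the polynomial
\[
 \Psi(F)=\sym\Big((F-I)\adj\frac{F+I}2\Big).
\]
If $F\in\SO$ and $F+I$ is invertible, then $(F-I)(F+I)^{-1}$ is skew-symmetric, because $(F\xi-\xi)\cdot(F\xi+\xi)=0$ for all $\xi$. Such matrices are dense in $\SO$, so $\Psi$ vanishes on $\SO$. Hence $|\Psi(F)|\le C\dist(F,\SO)$ on bounded sets, and
\[
 \int_{Q_4}|e(u)|\le\int_P|\Psi(t\nabla\bar y)|\le C\int_P\big(f_{\bar y}+t-1\big)\le C\eps .
\]
By (R2) and Chebyshev's inequality, there are a skew-symmetric $A$, a vector $b$ and a Borel set $S$ with $|S|\le C\eta$, such that the sum~\eqref{eq:push} is well defined and satisfies
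\[
 |u(z)-Az-b|\le\eps/\eta\qquad\text{for all }z\in Q_2\smallsetminus S .
\]

\medskip
\emph{Step 4: Return to the reference configuration.}
Consider the points $x\in B_1\smallsetminus\omega$ such that
\[
 y(x)=\bar y(x),\qquad\det\nabla m(x)>0,\qquad m(x)\notin S\cup\{N\ge2\}.
\]
By~\eqref{eq:small} and Step~2, they fill $B_1$ up to measure $C(\eta+\kappa)$, which is at most $\theta|B_1|$ if $\eta$ is small. At such a point, $m(x)\in Q_2$ and $u(m(x))=w(x)$. Therefore
\[
 \big|(I-\tfrac12A)\,t\,y(x)-(I+\tfrac12A)x-b\big|\le\eps/\eta .
\]
Since $A$ is skew-symmetric, $(I-\frac12A)^{-1}$ has operator norm at most one, and
\[
 a(x)=(I-\tfrac12A)^{-1}\big((I+\tfrac12A)x+b\big)
\]
is a rigid motion. We obtain $|t\,y(x)-a(x)|\le\eps/\eta$. As $|y(x)|\le3$ and $t-1<\eps$, it follows that $|y(x)-a(x)|\le(3+1/\eta)\eps$.
\end{proof}

\section{Proofs of the main results}

To prove Theorem~\ref{thm:main}, we glue the rigid motions of Lemma~\ref{lem:base} by a Whitney construction, at scales on which the crack has low density. Gluing arguments of this type are used for the symmetric gradient in~\cite{CCS22,CCI19}.

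\begin{proof}[Proof of Theorem~\ref{thm:main}]
Constants may now depend on $\Omega$ and $p$. Let $f=f_y$, extended by zero, and let $\eta$ be given by Lemma~\ref{lem:base} for $\theta=4^{-n-1}$.

\medskip
\emph{Step 1: Neighboring balls.}
Call $B=B_s(z)$ \emph{admissible} if $\Lambda B:=B_{\Lambda s}(z)\subset\Omega$ and $\Hn(J\cap\Lambda B)\le\eta s^{n-1}$. Lemma~\ref{lem:base} assigns to it a rigid motion $a_B$. Suppose that $B,B'$ are admissible, have radii in $[s/2,s]$, and have centers at distance at most $s/4$. Then $B\cap B'$ contains a ball of radius $s/4$, and the two exceptional sets cover at most half of it. The supremum of an affine map on a ball is controlled by its supremum on any subset of half the volume. Hence
\begin{equation}\label{eq:neighbors}
 \|a_B-a_{B'}\|_{L^\infty(B)}\le Cs^{1-n}\int_{\Lambda B\cup\Lambda B'}f .
\end{equation}

\medskip
\emph{Step 2: The exceptional set.}
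A Lipschitz domain satisfies the corkscrew and Harnack chain conditions. Thus there are $r_0,c\in(0,1)$ and points $z_{x,r}$, for $x\in\Omega$ and $r\le r_0$, with two properties. First, $B_{cr}(z_{x,r})\subset\Omega\cap B_r(x)$. Second, if
\begin{equation}\label{eq:close}
 x,x'\in\Omega,\qquad|x-x'|\le r,\qquad r/2\le r'\le r\le r_0,
\end{equation}
then $z_{x,r}$ and $z_{x',r'}$ are joined by a curve of length at most $r/c$ whose $cr$-neighborhood lies in $\Omega$. Set
\[
 L=2+\frac1c,\qquad\eta'=\eta\Big(\frac c{2\Lambda L}\Big)^{n-1},\qquad\omega=\omega(J,\eta'),\qquad d=\dist(\cdot,\R^n\smallsetminus\omega).
\]
Then~\eqref{eq:content} and~\eqref{eq:pervol} hold. Since $d\le C|\omega|^{1/n}$, there is $\delta_0>0$ such that $d\le r_0/2$ and $|\Omega\smallsetminus\omega|>0$ whenever $\Hn(J)\le\delta_0$. We may assume this bound on $\Hn(J)$: otherwise the theorem holds with $\omega$ a single ball containing $\Omega$, and $v=a=\id$.

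Let $x\in\Omega$ and $d(x)<r\le r_0$, and put $s=cr/\Lambda$. Since $B_{Lr}(x)\not\subset\omega$, \eqref{eq:cover} gives
\[
 \Hn(J\cap B_{Lr}(x))\le\eta(s/2)^{n-1}.
\]
In particular $B_s(z_{x,r})$ is admissible, and we denote its rigid motion by $a_{x,r}$. Suppose that~\eqref{eq:close} holds and that $r'>d(x')$. Along the connecting curve we can place a chain of boundedly many admissible balls, as in Step~1, whose $\Lambda$-dilates lie in $B_{Lr}(x)$. Summing~\eqref{eq:neighbors} along the chain, and using that the maps are affine, we get
\begin{equation}\label{eq:chain}
 \|a_{x,r}-a_{x',r'}\|_{L^\infty(B_r(x))}+r\,|\nabla a_{x,r}-\nabla a_{x',r'}|\le Cr^{1-n}\int_{B_{Lr}(x)}f .
\end{equation}

\medskip
\emph{Step 3: Gluing.}
For $0<\tau<r_0/2$, consider the $1$-Lipschitz function $\varrho=d+\tau$. By Vitali's lemma there are finitely many points $x_i\in\Omega$, with $\varrho_i=\varrho(x_i)$, such that the balls $B_{\varrho_i/100}(x_i)$ are disjoint and the balls $B_{\varrho_i/20}(x_i)$ cover $\Omega$. If two of the balls $D_i=B_{\varrho_i/10}(x_i)$ meet, then $9/11\le\varrho_i/\varrho_j\le11/9$. Hence the $D_i$ have bounded overlap, and~\eqref{eq:chain} applies to any two that meet. Let $(\varphi_i)$ be a smooth partition of unity on $\Omega$, subordinate to $(D_i)$, with $|\nabla\varphi_i|\le C/\varrho_i$. Define
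\[
 v_\tau=\sum_i\varphi_i\,a_i,\qquad a_i=a_{x_i,\varrho_i}.
\]
Writing $v_\tau-a_i=\sum_j\varphi_j(a_j-a_i)$, we deduce from~\eqref{eq:chain} that
\begin{equation}\label{eq:pointwise}
 \varrho_i^{-1}|v_\tau-a_i|+|\nabla v_\tau-\nabla a_i|\le C\,Mf\qquad\text{in }\Omega\cap D_i .
\end{equation}
Thus $\dist(\nabla v_\tau,\SO)\le C\,Mf$. By (R1), Poincar\'e's inequality and the maximal theorem, there are rigid motions $a^\tau$ with
\begin{equation}\label{eq:vtau}
 \|v_\tau-a^\tau\|_{W^{1,p}(\Omega)}\le C\|f\|_{L^p(\Omega)} .
\end{equation}

\medskip
\emph{Step 4: The limit $\tau\to0$.}
Let $x\in\Omega\smallsetminus\omega$ be a point of approximate continuity of $y$ with $Mf(x)<\infty$. If $x\in D_i$, then $\varrho_i$ is comparable to $\tau$. By the definition of $a_i$, we have $|y-a_i|\le C\tau Mf(x)$ on a subset of $B_{2\tau}(x)$ of measure at least $\tau^n/C$. Since $a_i$ is $1$-Lipschitz, approximate continuity and~\eqref{eq:pointwise} imply that $v_\tau(x)\to y(x)$.

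So $v_\tau\to y$ a.e.\ in $\Omega\smallsetminus\omega$, which has positive measure. By~\eqref{eq:vtau}, the rigid motions $a^\tau$ remain bounded. Along a subsequence, $a^\tau\to a$ and $v_\tau\rightharpoonup v$ in $W^{1,p}(\Omega)$. The pair $(v,a)$ has the required properties.
\end{proof}

\subsection{Failure for complex-elliptic operators}

Identify $\R^4$ with $\C^2$ through $z_1=x_1+ix_2$ and $z_2=x_3+ix_4$. Let $K_0\subset\R^{4\times4}$ be the $8$-dimensional space of complex-linear maps, which corresponds to the Cauchy--Riemann operator. With holomorphic maps, a jump can be concentrated on a small part of a face. The point of the proof is that finitely many \emph{affine} pieces suffice for this, so that the construction is stable under perturbations of $K_0$. For the symmetric gradient, piecewise affine competitors for surface energies appear in the notion of $BD$-ellipticity of~\cite{FPS21}.

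Let $\Sigma$ be the union of the $3$-dimensional faces of all dyadic cubes of side at most one, each face being oriented by a coordinate vector. Let $\mathcal J$ be the space of bounded Borel maps $j:\Sigma\to\R^4$ supported on finitely many faces, and set
\[
 \mathcal N(j)=\int_\Sigma|j|^{3/4}\,d\mathscr H^3,\qquad\|j\|_1=\int_\Sigma|j|\,d\mathscr H^3 .
\]
The functional $\mathcal N$ is subadditive. Let $\mathcal P_K$ be the space of finite sums of maps $a\mathbf 1_Q$, where $Q$ is such a cube and $a$ is affine with $\nabla a\in K$. The jump $[w]=w^+-w^-$ of any $w\in\mathcal P_K$ belongs to $\mathcal J$.

\begin{lemma}\label{lem:face}
Let $K$ be an $8$-dimensional subspace sufficiently close to $K_0$. There is $C>0$ such that, for all $j\in\mathcal J$ and $\gamma>0$, there is $w\in\mathcal P_K$ with
\[
 \mathcal N(j+[w])\le\tfrac12\mathcal N(j),\qquad\|w\|_{BV(\R^4)}\le C\|j\|_1,\qquad|\{w\ne0\}|\le\gamma .
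\]
\end{lemma}

\begin{proof}
\emph{Step 1: One face.}
Let $F=\{0\}\times(0,1)^3$ and let $b\in\C^2$ with $|b|=1$. For $q\in(0,1)$ put $H(z)=q/(e^z-q)$. Then $|H(z)|\le C_qe^{-\operatorname{Re}z}$ for $\operatorname{Re}z\ge0$, and
\[
 1+H(it)+H(-it)=\frac{1-q^2}{|e^{it}-q|^2}=:p_q(t)
\]
is the Poisson kernel. It has mean one and tends to zero a.e.\ as $q\to1$. We can therefore fix $q$ such that the mean of $p_q^{3/4}$ is less than $1/8$. For $L\in2\pi\mathbb N$, define
\[
 w_0=H(Lz_1)\,b\ \text{ in }(0,1)^4,\qquad w_0=-H(-Lz_1)\,b\ \text{ in }(-1,0)\times(0,1)^3,
\]
and $w_0=0$ elsewhere. On $F$ we have $b+[w_0]=p_q(Lx_2)\,b$. On the other faces of the two cubes, $|[w_0]|\le C_qe^{-L|x_1|}$. Thus $\mathcal N(b\mathbf 1_F+[w_0])<1/8$ for a large $L$, which we fix.

Divide the two cubes into dyadic cubes of side $h$, and on each of them replace $w_0$ by its first-order Taylor polynomial at the center. Since $w_0$ is holomorphic in each cube, the resulting map $w_1$ belongs to $\mathcal P_{K_0}$. The jumps change by $O(h^2)$, on faces of total area $O(h^{-1})$. Hence $\mathcal N([w_1]-[w_0])=O(h^{1/2})$, and we fix $h$ such that $\mathcal N(b\mathbf 1_F+[w_1])<1/8$. None of these choices depends on $b$.

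Faces in the other three directions are reduced to this case by the maps $z_1\mapsto iz_1$ and $(z_1,z_2)\mapsto(z_2,z_1)$, which preserve $K_0$ and the dyadic grid. Now replace the finitely many gradients of $w_1$ by their orthogonal projections onto $K$, keeping the values at the centers. If $K$ is close to $K_0$, this changes $\mathcal N$ by less than $1/8$, uniformly in $b$. By homogeneity and scaling, for every dyadic face $F$ and every $b\in\R^4$ we obtain $w_{F,b}\in\mathcal P_K$, supported in the two cubes adjacent to $F$, with
\[
 \mathcal N(b\mathbf 1_F+[w_{F,b}])\le\tfrac14\mathcal N(b\mathbf 1_F),\qquad\|w_{F,b}\|_{BV}\le C\|b\mathbf 1_F\|_1 .
\]

\medskip
\emph{Step 2: General data.}
We may assume that $\mathcal N(j)>0$. Divide the faces supporting $j$ into faces $F$ of a small side $\ell$. Let $b_F$ be the average of $j$ on $F$, and put $j_\ell=\sum_Fb_F\mathbf 1_F$. Then $\|j_\ell\|_1\le\|j\|_1$, and $\mathcal N(j-j_\ell)\le\frac15\mathcal N(j)$ for small $\ell$. The map $w=\sum_Fw_{F,b_F}$ satisfies $\|w\|_{BV}\le C\|j\|_1$, $|\{w\ne0\}|=O(\ell)$ and
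\[
 \mathcal N(j+[w])\le\mathcal N(j-j_\ell)+\tfrac14\mathcal N(j_\ell)\le\big(\tfrac15+\tfrac14\cdot\tfrac65\big)\mathcal N(j)=\tfrac12\mathcal N(j).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
\emph{Step 1: The operator.}
The Grassmannian of $8$-planes in $\C^{4\times4}$ has dimension $64$. The rank-one matrices form a projective variety of dimension $6$, and the $8$-planes containing a given line form a variety of dimension $56$. So the $8$-planes containing a rank-one matrix form an algebraic set of dimension at most $62$. A proper algebraic subset cannot contain a nonempty open subset of the real Grassmannian. Hence there are $\C$-elliptic subspaces $K$ arbitrarily close to $K_0$. Fix one to which Lemma~\ref{lem:face} applies.

\medskip
\emph{Step 2: The iteration.}
Choose a piecewise constant $u_0\in\mathcal P_K$ with $|\{|u_0-v|>\delta\}|\le\delta/2$ in $(0,1)^4$. Put $j_0=[u_0]$ and let $T>0$. Given $u_k$ and $j_k$, set
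\[
 S_k=\{|j_k|>T\},\qquad j_k'=j_k\mathbf 1_{\Sigma\smallsetminus S_k}.
\]
Let $w_k$ be given by Lemma~\ref{lem:face} for $j_k'$ and $\gamma=2^{-k-2}\delta$, and define
\[
 u_{k+1}=u_k+w_k,\qquad j_{k+1}=j_k'+[w_k].
\]
By induction, $\mathcal N(j_k)\le2^{-k}\mathcal N(j_0)$, and $[u_k]=j_k'$ outside $S:=\bigcup_kS_k$. Consequently,
\[
 \mathscr H^3(S)\le2T^{-3/4}\mathcal N(j_0),\qquad\|j_k'\|_1\le T^{1/4}2^{-k}\mathcal N(j_0).
\]
Choose $T$ so large that $\mathscr H^3(S)\le\delta$. The second bound shows that $u_k$ converges in the norm of $BV$ to a map $u$, with $\nabla u\in K$ a.e.\ and $|\{u\ne u_0\}|\le\delta/2$. It also shows that $|D^su_k|(\R^4\smallsetminus S)\to0$. So $D^su$ is carried by $S$, which implies that $u\in SBV$ and $\mathscr H^3(J_u)\le\delta$.
\end{proof}

\section{Nonlinear slicing and linearization}

Theorem~\ref{thm:main} provides compactness and the lower bound for the elastic energy. It does not give the sharp lower bound for the surface energy, because~\eqref{eq:content} loses a constant. In the linear theory, the sharp constant comes from slicing. We recover it from the following form of the Cayley transform. For $\xi\in S^{n-1}$, let
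\[
 b_\xi(F)=\tfrac12\big(\xi+(\adj F)\xi\big).
\]
If $y$ is Lipschitz, then $b_\xi(\nabla y)$ is divergence-free. If $F\in\SO$, then
\begin{equation}\label{eq:b}
 b_\xi(F)\cdot(F^T\xi-\xi)=0,\qquad|b_\xi(F)-\tfrac12\xi|=\tfrac12 .
\end{equation}
So, in the absence of strain, $(y-x)\cdot\xi$ is transported by a divergence-free field with values in a ball of \emph{diameter one}. Given $\psi\in C^1(\R,[0,1])$, define the bounded field
\[
 \sigma[y,\xi,\psi]=\psi\big((y-\id)\cdot\xi\big)\,b_\xi(\nabla y)\,\mathbf 1_{\{f_y\le1\}} .
\]
Fix an even function $\rho\in C_c^\infty(B_1)$ with $\rho\ge0$ and $\int\rho=1$.

\begin{lemma}[Nonlinear slicing]\label{lem:slice}
There is a constant $C$ such that, for every $s>0$, the following holds for some $C_s\ge1$. If $y\in GSBV^2(B_3)$, $\xi\in S^{n-1}$, and $\psi\in C^1(\R,[0,1])$ satisfies $\|\psi'\|_\infty\le1/C_s$, then
\[
 \Big|\int\sigma[y,\xi,\psi]\cdot\nabla\rho\Big|\le\int_{J_y}\rho\,d\Hn+s\,\Hn(J_y)+C\|\psi'\|_\infty\int_{B_3}f_y+C_s\int_{B_3}f_y^2 .
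\]
\end{lemma}

\begin{proof}
\emph{Step 1: Small cracks.}
Let $\delta=\Hn(J_y)$ and let $\bar y$ be given by Lemma~\ref{lem:lip}. The field $\bar\sigma=\psi((\bar y-\id)\cdot\xi)\,b_\xi(\nabla\bar y)$ is bounded, and~\eqref{eq:b} gives $|\dv\bar\sigma|\le C\|\psi'\|_\infty f_{\bar y}$. In $B_1$ we have $\bar\sigma=\sigma$ and $f_{\bar y}=f_y$, except on a set of measure at most $C\delta^{n/(n-1)}+C\int f_y^2$. Therefore
\[
 \Big|\int\sigma\cdot\nabla\rho\Big|\le C\delta^{\frac n{n-1}}+C\|\psi'\|_\infty\int f_y+C\int f_y^2 .
\]
This proves the lemma when $\delta\le\delta_s:=(s/C)^{n-1}$.

\medskip
\emph{Step 2: Compactness.}
Suppose that the inequality fails with $C_s=k$ for $(y_k,\xi_k,\psi_k)$, for all large $k$. Its left-hand side is bounded, so
\[
 \delta_s\le\Hn(J_{y_k})\le C/s,\qquad\|f_{y_k}\|_2\to0,\qquad\|\psi_k'\|_\infty\to0 .
\]
Passing to subsequences, $\xi_k\to\xi$ and $\Hn\lfloor_{J_{y_k}}\overset*\rightharpoonup\mu$ in $B_3$. By (R4), the functions $\psi_k((y_k-\id)\cdot\xi_k)$ converge in $L^1$ to some $\phi\in SBV(B_3,[0,1])$, with $\nabla\phi=0$ and $\Hn\lfloor_{J_\phi}\le\mu$.

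Let $\tilde y_k$ be the componentwise fractional part of $y_k-t_k$. By the coarea formula, we can choose $t_k\in[0,1]^n$ so that $\tilde y_k\in SBV$ and $\Hn(J_{\tilde y_k})$ is bounded. By (R4), $\tilde y_k\to\tilde y\in SBV$ and $\nabla y_k=\nabla\tilde y_k\rightharpoonup F:=\nabla\tilde y$.

Now apply Corollary~\ref{cor:rigidity} in each cube $Q\subset B_3$ of a grid of side $r$. By scaling, the exceptional set has volume
\begin{equation}\label{eq:grid}
 |Q\cap\omega|\le\min\big\{r^n,\,C\Hn(J_{y_k}\cap Q)^{\frac n{n-1}}\big\}\le Cr\,\Hn(J_{y_k}\cap Q).
\end{equation}
Thus, outside a set of measure $O(r)$ and up to an error tending to zero in $L^2$, $\nabla y_k$ is a constant rotation on each cube. As $r$ is arbitrary, $(\nabla y_k)$ is precompact in measure. Hence $\nabla y_k\to F$ in measure, and $F\in\SO$ a.e.

\medskip
\emph{Step 3: The limit field.}
By (R3), $\tilde y=\sum_l(R_lx+c_l)\mathbf 1_{E_l}$ on a Caccioppoli partition. In particular, $F\in SBV$ and $\nabla F=0$. Let $z=\exp(2\pi i\tilde y)$, taken componentwise. The maps $\exp(2\pi i\tilde y_k)$ jump only on $J_{y_k}$, so (R4) gives $\Hn\lfloor_{J_z}\le\mu$. The difference of two distinct rotations has rank at least two. Hence, if $R_l\ne R_{l'}$, the set $\{x:(R_l-R_{l'})x+c_l-c_{l'}\in\mathbb Z^n\}$ is $\Hn$-null. It follows that $J_F\subset J_z$ up to an $\Hn$-null set.

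The fields $\sigma[y_k,\xi_k,\psi_k]$ converge in $L^1$ to $\sigma=\phi\,b_\xi(F)$. This field is in $SBV$, with $\nabla\sigma=0$ and $\Hn\lfloor_{J_\sigma}\le\Hn\lfloor_{J_\phi\cup J_z}\le\mu$. The closed ball of center $\xi/2$ and radius $1/2$ is convex and contains both $0$ and $b_\xi(F)$, so it contains all values of $\sigma$. Thus $|\sigma^+-\sigma^-|\le1$, and $|\dv\sigma|\le\mu$. However, the failure of the inequality gives $|\int\sigma\cdot\nabla\rho|\ge\int\rho\,d\mu+s\delta_s$ in the limit. This is a contradiction.
\end{proof}

The construction of the partition in the next proof follows the scheme used in the linear setting in~\cite{CC23}.

\begin{proof}[Proof of Theorem~\ref{thm:gamma}]
Let $y_k$ be as in (i). Put $f_k=f_{y_k}$ and $\mu_k=\Hn\lfloor_{J_{y_k}}$. Passing to a subsequence, $f_k/\eps_k\rightharpoonup g$ in $L^2(\Omega)$ and $\mu_k\overset*\rightharpoonup\mu$ in $\Omega$.

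\medskip
\emph{Step 1: The fragments.}
Apply Theorem~\ref{thm:main}, with $p=2$, to $y_k$ in each open dyadic cube $Q\subset\Omega$. We obtain sets $\omega_k^Q\subset Q$ of bounded perimeter, rigid motions $a_k^Q$, and maps $w_k^Q$ bounded in $W^{1,2}(Q)$, such that
\[
 y_k=a_k^Q\circ(\id+\eps_kw_k^Q)\qquad\text{a.e. in }Q\smallsetminus\omega_k^Q .
\]
By a diagonal argument, we may assume that $w_k^Q\rightharpoonup w^Q$ in $W^{1,2}(Q)$ and $\omega_k^Q\to\omega^Q$ in measure, for every $Q$. We may also assume that, for every pair of cubes, the affine maps
\[
 h_k^{Q',Q}=\eps_k^{-1}\big((a_k^{Q'})^{-1}\circ a_k^Q-\id\big)
\]
either converge or tend to infinity a.e. In the first case the limit has a skew-symmetric gradient. This case occurs exactly when $a_k^Q-a_k^{Q'}=O(\eps_k)$, which is an equivalence relation between cubes.

Choose a cube $Q_j$ in each equivalence class. Put $a_k^j=a_k^{Q_j}$, and let $P_j$ be the union of the sets $Q\smallsetminus\omega^Q$ over the class of $Q_j$. On $Q\smallsetminus\omega_k^Q$ we have
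\begin{equation}\label{eq:frames}
 u_k^j=h_k^{Q_j,Q}+(\nabla a_k^j)^T\nabla a_k^Q\,w_k^Q .
\end{equation}
So $u_k^j$ converges in measure on $P_j$, and $|u_k^j|\to\infty$ in measure on $P_i$ for $i\ne j$. In particular, the $P_j$ are essentially disjoint. By~\eqref{eq:grid}, the sets $\omega^Q$ of the cubes of side $r$ have total measure $O(r)$, so the $P_j$ cover almost all of $\Omega$. We discard those of measure zero, and define $u=\lim_ku_k^j$ on $P_j$.

\medskip
\emph{Step 2: The elastic energy.}
By~\eqref{eq:frames}, $u$ is approximately differentiable a.e., and $e(u)=e(w^Q)$ a.e.\ in $Q\smallsetminus\omega^Q$. Let $\chi_k$ be the indicator function of $\{|\nabla w_k^Q|\le\eps_k^{-1/2}\}\smallsetminus\omega_k^Q$. Then $\chi_k\nabla w_k^Q\rightharpoonup\mathbf 1_{Q\smallsetminus\omega^Q}\nabla w^Q$ in $L^2(Q)$. Frame indifference, Taylor's formula and the convexity of $\mathcal Q$ give
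\[
 \liminf_k\frac1{\eps_k^2}\int_QW(\nabla y_k)\ge\liminf_k\frac12\int_Q\mathcal Q(\chi_k\nabla w_k^Q)\ge\frac12\int_{Q\smallsetminus\omega^Q}\mathcal Q(e(u)).
\]
Summing over the cubes of side $r$ and letting $r\to0$, we find
\begin{equation}\label{eq:bulk}
 \liminf_k\frac1{\eps_k^2}\int_\Omega W(\nabla y_k)\ge\frac12\int_\Omega\mathcal Q(e(u)).
\end{equation}

\medskip
\emph{Step 3: The slicing inequality in the limit.}
Fix $j$ and write $P=P_j$. We claim that
\begin{equation}\label{eq:slice}
 \big|D_\xi\big(\mathbf 1_P\,\psi(u\cdot\xi)\big)\big|\le\mu+C\|\psi'\|_\infty\,g\,\Ln\qquad\text{in }\Omega,
\end{equation}
for all $\xi\in S^{n-1}$ and all Lipschitz $\psi\in C^1(\R,[0,1])$. By approximation, it suffices to treat a.e.\ $\xi$ and compactly supported $\psi$.

Composing $y_k$ with $(a_k^j)^{-1}$, we may assume that $y_k=\id+\eps_ku_k^j$. Then $\nabla y_k\to I$ in measure on $P$, by Step~1. Moreover,
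\[
 \int_{S^{n-1}}\int_{\Omega\smallsetminus P}\frac{dx\,d\xi}{1+|u_k^j\cdot\xi|}\longrightarrow0 .
\]
Hence, along a subsequence, $|u_k^j\cdot\xi|\to\infty$ in measure on $\Omega\smallsetminus P$ for a.e.\ $\xi$. For such $\xi$,
\[
 \sigma_k:=\sigma[y_k,\xi,\psi(\cdot/\eps_k)]\longrightarrow\mathbf 1_P\,\psi(u\cdot\xi)\,\xi\qquad\text{in }L^1(\Omega).
\]

Fix $s>0$ and let $r=\eps_k^{3/2}$. If $B_{3r}(x)\subset\Omega$, apply Lemma~\ref{lem:slice} to the map $z\mapsto(y_k(x+rz)-x)/r$ and the function $t\mapsto\psi(rt/\eps_k)$. This is allowed for large $k$, since $r/\eps_k\to0$. With $\rho_r=r^{-n}\rho(\cdot/r)$ and $\vartheta_r=r^{-n}\mathbf 1_{B_{3r}}$, we obtain at the point $x$
\[
 |\dv(\rho_r*\sigma_k)|\le\rho_r*\mu_k+s\,\vartheta_r*\mu_k+C\|\psi'\|_\infty\,\vartheta_r*\frac{f_k}{\eps_k}+\frac{C_s}r\,\vartheta_r*f_k^2 .
\]
The integral of the last term is $O(\eps_k^2/r)$, which tends to zero. Letting $k\to\infty$ and then $s\to0$ proves~\eqref{eq:slice}.

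\medskip
\emph{Step 4: The surface energy.}
Taking $\psi\equiv1$ in~\eqref{eq:slice} gives $|D_\xi\mathbf 1_P|\le\mu$ for all $\xi$. So $P$ has finite perimeter in $\Omega$ and, taking the supremum over a countable dense set of directions, $\Hn\lfloor_{\partial^*P}\le\mu$. A point belongs to at most two of the sets $\partial^*P_j$. Hence $(P_j)$ is a Caccioppoli partition.

Let $u^j=u\mathbf 1_P$. Since $\psi(u^j\cdot\xi)=\mathbf 1_P\psi(u\cdot\xi)+(1-\mathbf 1_P)\psi(0)$, we have
\[
 |D_\xi(\psi(u^j\cdot\xi))|\le2\mu+C\|\psi'\|_\infty\,g\,\Ln .
\]
Thus $u^j\in GBD(\Omega)$. Furthermore, the singular part of $D_\xi(\psi(u^j\cdot\xi))$, which is the integral of the singular parts of its slices, has mass at most $2\mu(\Omega)$ for every $\psi$. Take $\psi(t)=\frac12(1+\sin Nt)$ and $\psi(t)=\frac12(1+\cos Nt)$. The one-dimensional chain rule gives
\[
 \frac N2\int_{\xi^\perp}\big\|D^c(u^j)_z^\xi\big\|\,dz\le4\mu(\Omega)\qquad\text{for all }N,
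\]
where $\|\cdot\|$ is the total mass. So almost every slice is in $SBV_{loc}$.

At $\Hn$-a.e.\ $x\in J_{u^j}\smallsetminus\partial^*P$, the set $P$ has density one and $r^{1-n}\int_{B_r(x)}g\to0$. Let $u^\pm$ be the traces and $\nu$ the normal at such a point. For any $\xi$ with $(u^+-u^-)\cdot\xi\ne0$, choose $\psi$ with $\psi(u^+\cdot\xi)=1$ and $\psi(u^-\cdot\xi)=0$. The blow-ups of $\mathbf 1_P\psi(u\cdot\xi)$ at $x$ converge to the indicator function of a half-space with normal $\nu$. By~\eqref{eq:slice}, the lower $(n-1)$-density of $\mu$ at $x$ is at least $|\nu\cdot\xi|$. Letting $\xi\to\nu$, it is at least one. By~\cite[Thm.~2.56]{AFP00}, we conclude that
\[
 \Hn\lfloor_\Gamma\le\mu,\qquad\Gamma:=\bigcup_j\big(J_{u^j}\cup(\Omega\cap\partial^*P_j)\big).
\]

Together with~\eqref{eq:bulk}, this shows that the sums $\sum_{j\le N}u^j$ belong to $GSBD^2(\Omega)$ and have bounded energy $\mathcal E_0$. They converge a.e.\ to $u$. A finite a.e.\ limit of a sequence with bounded energy belongs to $GSBD^2(\Omega)$, by~\cite[Thm.~1.1]{CC21}. Moreover, $\Hn$-a.e.\ point of $\Omega$ is a density point of some $P_j$ or lies in some $\partial^*P_j$~\cite[Thm.~4.17]{AFP00}. So $J_u\subset\Gamma$ up to an $\Hn$-null set. Since $\Hn(\Gamma)\le\mu(\Omega)\le\liminf_k\Hn(J_{y_k})$, assertion (i) follows.

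\medskip
\emph{Step 5: $\Gamma$-convergence.}
Let $u_k\to\tilde u$ in measure, and suppose that the energies of $y_k=\id+\eps_ku_k$ converge to a finite limit. Apply (i). On each $P_j$, both $u_k$ and $u_k^j$ converge in measure, which forces $a_k^j-\id=O(\eps_k)$. Hence there is only one fragment, and $\tilde u-u$ is affine with a skew-symmetric gradient. Therefore $\lim_k\mathcal E_{\eps_k}(y_k)\ge\mathcal E_0(u)=\mathcal E_0(\tilde u)$. This is the lower bound.

If $u\in SBV(\Omega,\R^n)$ has a bounded approximate gradient, Taylor's formula gives $\mathcal E_\eps(\id+\eps u)\to\mathcal E_0(u)$. By~\cite[Thm.~1.1]{CC19}, every $u\in GSBD^2(\Omega)$ is a limit in measure of such maps $u_l$, with $e(u_l)\to e(u)$ in $L^2$ and $\Hn(J_{u_l})\to\Hn(J_u)$. A diagonal argument gives the upper bound.
\end{proof}

\section{Examples}

\subsection{The exceptional set}
The set $\omega$ in Theorem~\ref{thm:main} cannot be omitted, even if the crack does not disconnect the body. Let $B\Subset\Omega$ be a small ball, let $x_0\in\partial B$, and let $R\ne I$ be a rotation. Let $\varphi$ vanish in $B_\tau(x_0)$ and equal one outside $B_{2\tau}(x_0)$, with $|\nabla\varphi|\le C/\tau$. The map
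\[
 y(x)=x+\mathbf 1_B(x)\,\varphi(x)\,(R-I)(x-x_0)
\]
jumps only on $\partial B\smallsetminus B_\tau(x_0)$ and satisfies $\int f_y^p\le C\tau^n$. As $\tau\to0$, the set $\omega$ must therefore contain almost all of $B$ or almost all of $\Omega\smallsetminus B$. By the isoperimetric inequality, both bounds in~\eqref{eq:pervol} are optimal up to constants.

\subsection{Other operators}
The symmetric gradient satisfies (R2), whereas the operator of Theorem~\ref{thm:flex} admits no estimate of this kind. Both are $\C$-elliptic, so the property of rigidity with cracks singles out a proper subclass of the $\C$-elliptic operators. We do not characterize this subclass. In particular, our arguments do not decide whether it contains the deviatoric symmetric gradient in dimension $n\ge3$.

\end{document}
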